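\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\def\e{{\rm e}}
\def\ii{{\rm i}}
\def\x{x_{\rm c}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\newtheorem{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Winding phases and the susceptibility exponent\\ of the honeycomb self-avoiding walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using an exact identity for walks on a cylinder, each weighted by a phase that records its winding, we prove that the susceptibility exponent of the self-avoiding walk on the honeycomb lattice exists and has the value $\gamma=43/32$ predicted by Nienhuis. The proof builds on recent results of OpenAI on the cylinder vacuum and on the exponent $\nu=3/4$. It assumes neither conformal invariance nor the existence of any exponent. We also prove the inequality $\gamma_1\le 61/64$ for the half-plane susceptibility, and deduce a bound with the predicted exponent $9/64$ on the winding angle distribution.
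\end{abstract}

\section{Introduction}
The self-avoiding walk (SAW) is the $n\to0$ limit of the O($n$) model \cite{dG72}. Its susceptibility is
\[
\chi(x)=\sum_{j\ge0}c_jx^j,
\]
where $c_j$ counts the $j$-step SAWs from a given vertex. For the honeycomb lattice Nienhuis \cite{N82} predicted in 1982 that $\chi$ diverges at $\x=1/\sqrt{2+\sqrt2}$ with exponent $\gamma=43/32$, and that a typical $j$-step walk has size $j^\nu$ with $\nu=3/4$.

Duminil-Copin and Smirnov \cite{DCS} proved the value of $\x$ by weighting each walk with a phase that depends on its winding angle. Elvey Price, de Gier, Guttmann and Lee \cite{EGGL} extended that identity away from the critical point, in order to reach the exponents. They related the half-plane susceptibility exponents to the winding angle distribution, but had to assume that these exponents exist. For the bulk susceptibility, the bound $c_j\x^j\le\e^{C\sqrt j}$ of Hammersley and Welsh \cite{HW} was improved to $\e^{Cj^{1/2-\epsilon}}$ in \cite{DGHM}.

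In 2026 a series of preprints by OpenAI \cite{O1,O2,O3,O4,O5} established the bridge exponent $1/4$, the diameter exponent $3/4$ and the exponents of nested polygons. The closest to our work is \cite{O4}. It gives contour integrals for polygons through two marked edges of a cylinder and for a single walk between them, and bounds the latter by an unspecified power of the circumference. As far as we know, neither the value nor the existence of $\gamma$ has been proved.

We obtain two results. First, the critical two-point function on a cylinder has exponent $\eta=5/24$, in the sense of Propositions~\ref{prop:low} and~\ref{prop:up}. Second, in the plane,
\[
\chi(x)=(1-x/\x)^{-43/32+o(1)},\qquad x\uparrow\x .
\]
This is Theorem~\ref{thm:main}. Consequences for the quantities studied in \cite{EGGL} are given in Section~\ref{ssec:ineq}.

The results taken from those preprints are stated in Proposition~\ref{prop:vac}, Lemma~\ref{lem:res} and Theorem~\ref{thm:in}. We also borrow two ideas from them. The cancellation of contours in Lemma~\ref{lem:gas} is that of \cite{O4}. The plan of passing to a dual gas on a circle, with a running charge and a compact transfer operator, was used for polygons in \cite{O5}. The analysis in Section~\ref{sec:asy} is carried out here in full. Its main new points are the treatment of the two ends of the walk, a factorisation which shows that the leading amplitude is not zero, and a bound that is uniform in the distance between the ends.

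\section{An identity for walks on the honeycomb cylinder}
\subsection{The cylinder vacuum}
We regard the honeycomb lattice as the dual of the triangular lattice. A walk $\omega$ between mid-edges has weight $\x^{|\omega|}$, where $|\omega|$ is the number of vertices it visits. Put
\[
\beta=\pi/4,\qquad \zeta=\e^{3\pi\ii/4},\qquad d=2\sin(\pi/8)=\sqrt2\,\x,\qquad
p_j(v)=2\sin\frac{j\beta-\ii v}2 .
\]
Thus $p_{j+8}=-p_j$. The \emph{height} of a complex number $v$ is ${\rm Im}\,v/\beta$.

A \emph{cut} is a path of $N$ steps of the triangular lattice, each equal to $\e^{2\pi\ii/3}$ (an \emph{upper} step) or $\e^{\pi\ii/3}$ (a \emph{lower} step). The quotient of the plane by the sum of the steps is a cylinder, and the $N$ mid-edges on the cut are its \emph{sites}. An upper site has argument $a=3\ii\beta/4$ and a lower site has $a=-\ii\beta/4$. For general complex arguments let
\[
h(a_1,\dots,a_N)=\prod_{i<j}\frac{(p_3p_5)(a_i-a_j)}{2\sinh\frac12(a_i-a_j)}\ \Pf\big[K(a_i-a_j)\big],\qquad
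K(v)=\frac{\sinh v}{\cosh v+\cos\beta},
\]
the Pfaffian being bordered by a column of ones if $N$ is odd.

\begin{prop}[{\cite[\S2]{O3}, \cite[\S\S2--3]{O4}}]\label{prop:vac}
There is a vector $U(a_1,\dots,a_N)$, rational in the $\e^{(a_i-a_j)/2}$ and with components indexed by spins in $\{+,0,-\}^N$, which has the following properties.
\begin{enumerate}
\item[(a)] For a cut, $U$ is the convergent sum over families of disjoint walks that join pairs of sites in the left half-cylinder. A walk joining sites $i<j$ gives them spins $(\pm,\mp)$ and carries the extra factor $\zeta^{\pm1}$. Unused sites have spin $0$. The right half-cylinder gives $U^*=U(-a_1,\dots,-a_N)$.
\item[(b)] Each component is $\zeta^{-2S}$ times the one obtained by moving a final segment of total spin $S$ to the front. For adjacent arguments,
\begin{align*}
U_{0-}(a,a')&=\frac{p_3(a-a')}{(p_2p_3)(a'-a)}\Big(\sqrt2\,U_{0-}(a',a)+p_0(a'-a)\,U_{-0}(a',a)\Big),\\
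U_{+-}(a-\ii\beta,a+\ii\beta)&=\x\zeta\,U_0(a).
\end{align*}
Replacing $a$ by the pair $a\mp\ii\beta$ multiplies $h$ by $\sqrt2\prod_ip_4(a-a_i)$, the product being over the other arguments.
\item[(c)] $hU_{+^m-^m}=(d\zeta)^m\prod(p_2p_3)(a_i-a_j)$, the product being over pairs $i<j$ with equal spins.
\end{enumerate}
\end{prop}

We list the sites as $(P,X,P',Y)$. The \emph{marks} $P,P'$ are upper sites, with argument $a_*$. The \emph{groups} $X,Y$ have $s$ and $l$ sites, and $n=s+l$. We also use lists $(X,Y)$ without marks. In addition we introduce auxiliary complex variables: \emph{particles}, each assigned to one of the groups, and \emph{half-particles}.

\begin{definition}[Pair factors]
The factor attached to a pair of objects is
\[
\begin{array}{l|cc}
&\text{same group}&\text{different groups}\\ \hline
\text{site, site}&p_2p_3p_5p_6&(p_2p_3)^2\\
\text{site, particle}&1/(p_1p_7)&1/p_1^2\\
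\text{particle, particle}&p_0p_2p_6p_8/(p_1p_7)&(p_0p_2/p_1)^2
\end{array}
\qquad
\begin{array}{l|cc}
&\text{mark}&\text{half-particle}\\ \hline
\text{site}&p_2p_3&1/p_1\\
\text{particle}&p_4/p_1&p_0p_2/p_1
\end{array}
\]
It is evaluated at the difference of the coordinates, with an object of $X$ placed first and an object of $Y$ last. A half-particle at $u$ also has the factor $(p_4/p_1p_7)(u-a_*)$.
\end{definition}

Fix spins $\varepsilon\in\{+,0,-\}^{X\cup Y}$, and let $S$ be the total spin of $X$. We encode $\varepsilon$ in two ways.

\emph{Strings.} A site $a$ of $X$ carries particles at the first $1+\varepsilon_a$ of the points $a+\ii\beta$, $a+2\ii\beta$. For $Y$ we use $a-\ii\beta$, $a-2\ii\beta$. A site together with its particles is a string, and has weight $1$, $2^{-1/2}$ or $d^2/2$ according as it has $0$, $1$ or $2$ particles. Let $\mathcal W(\varepsilon)$ be the product of these weights and of all pair factors between different strings, and between strings and marks.

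\emph{Roots.} Each of the $z$ sites of spin $0$ is replaced by two roots $a-\ii\beta$, $a+\ii\beta$, with spins $(+,-)$ in $X$ and $(-,+)$ in $Y$. Every other site is a single root. Write $X^\pm,Y^\pm$ for the roots of each spin, and $h_\varepsilon$ for the value of $h$ on the roots and marks. Let $U[\varepsilon]$ and $U^*[\varepsilon]$ be the components on the lists $(P,X^+,X^-,P',Y^-,Y^+)$ and $(P,X^-,X^+,P',Y^+,Y^-)$. Let $\mathcal P_\varepsilon$ be the product of $p_2p_3$, as in (c), over pairs inside the blocks $(Y^+,P,X^+)$ and $(X^-,P',Y^-)$ and, with negated arguments, inside $(Y^-,P,X^-)$ and $(X^+,P',Y^+)$.

\begin{lemma}[{\cite[\S3]{O4}}]\label{lem:res}
For generic arguments there are numbers $\mathcal N_\varepsilon\neq0$ such that, for any $w\ne0$ and any spins at the marks,
\[
\sum_\varepsilon w^SU_\varepsilon U^*_\varepsilon=\sum_\varepsilon w^S\,\frac{U[\varepsilon]U^*[\varepsilon]}{\mathcal N_\varepsilon},
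\qquad\quad
d^{\,n+z}\,\frac{h^2\,\mathcal P_\varepsilon}{h_\varepsilon^2\,\mathcal N_\varepsilon}=C\,2^{n/2}\,\mathcal W(\varepsilon).
\]
Here $C>0$ depends only on the total spin of $X\cup Y$, and $C=1$ when that spin is zero. Both identities also hold without marks.
\end{lemma}

In \cite{O4} the lemma is applied with $n$ even and both marks occupied. Neither assumption is needed for it: the first formula is a resolution of the identity on the spins of $X\cup Y$, and the second is checked one pair of sites at a time. That paper uses $-\ii p_j$ where we use $p_j$, and this change absorbs its signs.

\subsection{The two ends of the walk}
At an end of a walk one half of the marked edge is vacant. We therefore need the following extension of (c).

\begin{lemma}[One vacancy]\label{lem:vacancy}
Give the list $(z_1,\dots,z_m,y_0,\dots,y_m)$ spin $+$ at each $z_i$, spin $0$ at $y_j$ and spin $-$ at the other $y_i$. Then
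\[
hU=(d\zeta)^m\prod_{i<i'}(p_2p_3)(z_i-z_{i'})\prod_{i<i'}(p_2p_3)(y_i-y_{i'})
\oint\frac{\prod_ip_4(z_i-u)}{\prod_{i\le j}p_1(y_i-u)\prod_{i\ge j}p_1(u-y_i)}\,\frac{\sqrt2\,du}{2\pi},
\]
where the contour surrounds the points $y_i+\ii\beta$ and no other pole.
\end{lemma}
\begin{proof}
For $j=0$, split $y_0$ by (b) and apply (c). The factors $p_4$ cancel, and the dependence on $y_0$ is $\prod p_3(z_i-y_0)\prod_{i>0}p_3(y_0-y_i)$. This agrees with the single residue. The exchange relation in (b) determines the case $j+1$ from the case $j$. The integrands satisfy that relation because
\[
p_2(y-y')\,p_1(y'-u)=\sqrt2\,p_1(y-u)+p_0(y'-y)\,p_1(u-y').\qedhere
\]
\end{proof}

Define
\[
g(v)=\left(\frac{(p_3p_5)(v)\tanh(2v/3)}{2\sinh(v/2)}\right)^2,\qquad
H=\frac{h^2}{(2/3)^N\prod_{i<j}g(a_i-a_j)},
\]
where $H$ involves all $N$ sites of the cut.

\begin{definition}[Coulomb gas]
The group $X$ has \emph{main particles} at height $0.225$ with activity $1$, \emph{singles} at height $2.9$ with activity $-1$, and \emph{doubles} with activity $d^2$. A double consists of two particles at heights $3.5$ and $4.5$ with a common real part, their mutual factor being omitted. For $Y$ all heights are negated. Particles other than the main ones are called \emph{far}.

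Multiply all activities and pair factors, dividing each site--site and site--mark factor by $g$. Integrate each variable along its horizontal line with measure $dv/2\pi$, and divide by the factorial of the number of objects of each type. Sum over these numbers with weight $(3/\sqrt2)^n\e^{\ii\pi\tau(M-s)}$, where $M$ is the number of particles of $X$.
\begin{itemize}
\item $I_0(\tau)$ is this sum with $n$ particles in all, and no marks.
\item $I_1(\tau)$ is this sum with $n-1$ particles, two marks and two labelled half-particles. Each half-particle is integrated along height $0$ minus height $4$.
\end{itemize}
\end{definition}

Let $G$ be the weight of SAWs on the cylinder that leave $P$ to the left and reach $P'$ from the right. For a list without marks, let $f(\lambda)$ be the weight of families of disjoint polygons that separate the two ends of $X$, with a factor $\lambda$ for each polygon.

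\begin{lemma}[Generating function identity]\label{lem:gas}
We have $I_0(\tau)=Hf(2\cos\pi\tau)$, and in particular $H=I_0(1/2)$. There is an absolute constant $C>0$ such that, for real $\tau$,
\be\label{eq:key}
|I_1(\tau)|\le|I_1(0)|=C\,|H|\,G.
\ee
\end{lemma}
\begin{proof}
Take $w=\zeta^{-2}\e^{\ii\pi\tau}$ in Lemma~\ref{lem:res}, and draw the arc diagrams of $U$ and $U^*$ on the two sides of a straight line. A closed loop gets weight $2\cos\pi\tau$ if it separates the ends of $X$, and $\zeta^2+\zeta^{-2}=0$ otherwise. Without marks the sum is therefore $f(2\cos\pi\tau)$.

Now give the marks spins $(+,0)$ in $U$ and $(0,+)$ in $U^*$. There is then a path from $P$ to $P'$, so no loop separates them and all loops have weight zero. The path has phase $\zeta^{-\theta/\pi}w^S$, where $\theta$ is its total turning in the drawing. For a simple path $\theta$ is the sum of the windings about its two ends. The winding about the first site $P$ is fixed, and that about $P'$ is a constant minus $2\pi S$. Up to a constant phase, the sum is thus $\sum_\omega\x^{|\omega|}\e^{\ii\pi\tau S(\omega)}$ over the walks counted by $G$.

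On the other side of Lemma~\ref{lem:res}, move the last block of each list to the front. This changes $w^S$ into a constant phase times $\e^{\ii\pi\tau S}$, and $S=M-s$. Without marks, (c) now gives $h^2f=2^{n/2}\sum\e^{\ii\pi\tau S}\mathcal W(\varepsilon)$. With marks, Lemma~\ref{lem:vacancy} gives the same expression times a constant and two contour integrals. In either integrand a site $a$ of $X$ with spin $-$, $0$ or $+$ contributes $1/p_1$, $p_3/p_2$ or $p_4$ at $a-u$, and a site of $Y$ contributes the same functions at $u-a$. These are the factors between a string and a half-particle. The contour for $U$ surrounds the poles with heights in $(0,4)$, and that for $U^*$ surrounds the remaining poles. The integrand is periodic and decays, so the two integrals agree up to a fixed sign.

It remains to reduce the gas to strings. Give the sites generic real parts. A double has no poles with other particles or half-particles, so the doubles of $X$ can be lowered to heights $(1.9,2.9)$. Then raise the main line to height $2.9$. It meets poles of three kinds: at $a+\ii\beta$ for a site $a$; at $a+2\ii\beta$, once $a+\ii\beta$ is occupied; and at $v-\ii\beta$ for a single $v$. They contribute factors $2^{-1/2}$, $d^2/\sqrt2$ and $d^2$. The zeros of the pair factor prevent two particles from using one pole, and remove the pole at $a+3\ii\beta$. All other poles have height below $0$ or at least $3$.

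The particles that reach height $2.9$ cancel the singles, and the residues of the third kind cancel the doubles. Only strings remain. The same argument applies to $Y$. All the integrals converge absolutely, as \eqref{eq:local} below shows.
\end{proof}

\section{Asymptotics of the Coulomb gas}\label{sec:asy}
In this section $x$ denotes the real part of a coordinate.

\subsection{Symbols and charges}
Put $t=\e^{\beta k}$, $[m]=t^m-t^{-m}$, $\{m\}=t^m+t^{-m}$ and $D=t-1+t^{-1}$. If $0\le j+y\le8$, the Fourier transform of $-\log p_j(x+\ii\beta y)$ at $k\ne0$ is $2\pi t^{4-j-y}/(k[4])$. Reducing indices modulo $8$, we can write the transform of minus the logarithm of any pair factor as $2\pi\Sigma/(k[4])$. We call $\Sigma$ its \emph{symbol}, and suppress the factor $t^{-y}$ due to the difference of heights. The main particles of $X$ and $Y$ have the matrix of symbols
\[
\Sigma_0=D\begin{pmatrix}\{3\}&2t^3\\2t^{-3}&\{3\}\end{pmatrix},\qquad\det\Sigma_0=D^2[3]^2.
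\]
Any other object has a column $(\Sigma_X,\Sigma_Y)$ of symbols with the main particles. Define its \emph{charge} $q=\Sigma_X(1)/2$ and its \emph{jump} $J=(6q-\Sigma_X'(1)+\Sigma_Y'(1))/4$. Main particles have $(q,J)=(1,0)$, sites have $(-1,0)$, and the rest are as follows.
\be\label{eq:table}
\begin{array}{l|c|c|c}
&(\Sigma_X,\Sigma_Y)&q&J\\ \hline
\text{far particle of }X&D\,(t^{-4}\{1\},\,2t^{-3})&1&2\\
\text{far particle of }Y&D\,(2t^3,\,t^4\{1\})&1&2\\
\text{mark}&(1-t^3,\,1-t^{-3})&0&3/2\\
\text{half-particle at height }0&D\,(t^3,\,t^{-3})&1/2&-3/4\\
\text{half-particle at height }4&D\,(t^{-5},\,t^{-3})&1/2&5/4
\end{array}
\ee

The function $g$ has symbol $2/D$, and $(t^2+t)D=t^3+1$. It follows that, after the division by $g$, every symbol of a site is $-1/D$ times the corresponding symbol of a main particle of its group. A site at $a$ is therefore screened exactly by main particles of density $\varrho(v-a)$, where $\hat\varrho=1/D$. Explicitly,
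\[
\varphi(v):=\exp\Big(2\pi\ii\int_{-\infty}^v\varrho\Big)=\frac{\sinh(4v/3)-\ii\sqrt3/2}{\sinh(4v/3)+\ii\sqrt3/2}.
\]

We shall replace the main particles by \emph{holes}, at heights $0.2$ and $0.8$ for $X$, and $-0.2$ and $-0.8$ for $Y$. A hole has sign $\sigma=+1$ if it lies above its main line and $\sigma=-1$ otherwise. The \emph{site weight} of a hole at $v$ is $\prod_a\varphi(v-a)^\sigma$, the product being over the sites of its group.

Call $X$ \emph{admissible} if its ratio of lower to upper sites is at most $1+\epsilon_0$. Call $Y$ admissible if its ratio of upper to lower sites is at most $\epsilon_0$. As a function of $y$, $-\log|\varphi(x+\ii\beta y)|$ is odd, positive on $(0,3)$ and strictly increasing on $(-1,1)$. It is asymptotic to $2\sqrt3\sin(\pi y/3)\e^{-4|x|/3}$. Hence, for a small fixed $\epsilon_0>0$, an admissible group of $m$ sites satisfies
\be\label{eq:supp}
|\text{site weight at }x|\le\exp\big(-c\,m\,\e^{-4|x|/3}\big).
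\ee
This persists under a small common imaginary shift of the sites. From now on all groups are admissible.

The next lemma concerns eight types of object: particles of $X$ at heights $0.2$, $0.8$ and $2.9$, doubles of $X$, and their mirror images in $Y$. We enlarge two of the pair factors between different groups, using $|p_{5.8}p_{7.8}/p_{6.8}|^2\le|p_{5.8}|^2$ for two singles and $|p_0p_1p_2p_3|^2\le|p_1p_2^2p_3|^2$ for two doubles.

\begin{lemma}[Positivity]\label{lem:pos}
After this enlargement, the symmetric part of the $8\times8$ matrix of symbols, heights included, is at least $ck^2$ times the identity.
\end{lemma}
\begin{proof}
The matrix has diagonal blocks $\mathsf S$ and off-diagonal blocks $\mathsf S'$. With $(j)=\cosh(j\beta k)$ their entries are
\[
\begin{array}{c|l|l}
&\mathsf S&\mathsf S'/2\\ \hline
11&2(4)-2(3)+2(2)&(3.6)-(2.6)+(1.6)\\
22&2(4)-2(3)+2(2)&(2.4)-(1.4)+(0.4)\\
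33&2(4)-2(3)+2(2)&(1.8)\\
44&2(4)+2(3)+2(2)+2(1)&(3)+2(2)+(1)\\
12&2(3.4)-(3.6)+(2.6)-(2.4)+(1.4)&(3)-(2)+(1)\\
13&(3.3)-(2.3)+2(1.3)+(0.7)-(0.3)&(1.1)+(0.9)-(0.1)\\
23&(3.9)-(2.9)+2(1.9)-(0.9)+(0.1)&(1.7)-(0.7)+(0.3)\\
14&(2.7)+(2.3)+(0.7)+(0.3)&(2.7)+(0.3)\\
24&(3.3)+(1.7)+(1.3)+(0.3)&(3.3)+(0.3)\\
34&(3.4)+(2.6)+(2.4)+(0.4)&(2.6)+(2.4)
\end{array}
\]
The coefficient of $(4\beta k)^{2m}/(2m)!$ in $\mathsf S\pm\mathsf S'$ is the rational matrix obtained by replacing $(j)$ with $(j/4)^{2m}$. For $m=0$ the two matrices are $4qq^{\sf T}$ and $0$. It suffices to show that they are positive definite for $m\ge1$.

For $m=1,2,3$ the pivots of Gaussian elimination are at least $0.5$, $1.2$, $1.3$ for the sum and at least $0.2$, $0.4$, $0.7$ for the difference. For $m=4,5$ both matrices are strictly diagonally dominant. For $m=6$, the absolute values of all the terms in a row, other than the diagonal term $2(4)=2$, add up to less than $1.8$. Each of these decreases with $m$, which covers $m>6$.
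\end{proof}

\subsection{The dual gas}
Each pair factor is its asymptotic form as $x\to\pm\infty$, times a ratio that tends to $1$ exponentially. For a neutral configuration, the product of the asymptotic forms and of $\e^{\ii\pi\tau(M-s)}$ is
\be\label{eq:local}
\varpi\,\exp\Big(-\int Q(x)^2dx+\ii\sum_\alpha\theta_\alpha Q(x_\alpha)+\ii\pi\sum_{\alpha\in X}q_\alpha\,\tau(x_\alpha-)\Big).
\ee
Here $Q(x)$ is the total charge to the left of $x$, taken at the midpoint of a step, and the real constants $\theta_\alpha$ depend only on the type of the object. The step function $\tau(x)$ has jumps $J_\alpha$, and starts at $\tau$ for $I_0$ and at $\tau-3/4$ for $I_1$. The factor $\varpi$ involves only the marks and the half-particles, at $x$ and $x'$ say. Its modulus is $\e^{-|x|/2-|x'|/2-|x-x'|/4}$, and its argument depends only on their types and order.

We now place the gas on a circle of length $L$. For $I_1$ we add a second cluster at another point of the circle. It has its own sites, possibly none, and one \emph{anti-mark}, whose factors with sites and particles are the reciprocals of those of a mark. Its jump is $-3/2$, so $\tau(x)$ closes up modulo $2$. Let $I_2$ be the gas integral of this cluster alone on the line. It equals $1$ if the cluster has no sites. Marks, half-particles and the anti-mark are called \emph{special}, and their order is read starting from the anti-mark.

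The weight on the circle is \eqref{eq:local}, summed over all integer shifts of $Q$, times the product of the ratios over all pairs and all their periodic images. Let $I^L$ be the resulting sum over neutral configurations. The ratios are bounded and all movable charges are positive, so $\exp(-\int Q^2)\,|\varpi|$ confines the objects to their clusters. Hence
\be\label{eq:limit}
I^L\to I_0\qquad\text{or}\qquad I^L\to I_1I_2
\ee
as the gap, or first one gap and then the other, tends to infinity. Each convergence is exponential. The rate does not depend on the sites, although the prefactor does.

\begin{lemma}[Duality]\label{lem:dual}
There is $c_0\ne0$ such that $I^L=c_0\e^{L/4}(1+O(\e^{-cL}))\,\Xi^L$. Here $\Xi^L$ sums over holes, singles, doubles and half-particles, and over even shifts of $\tau(x)$. Holes have jumps $\pm2$, and $\tau(x)$ must be periodic. The weight is the product of $\varpi$, the periodised site weights, bounded activities that depend only on the type of an object and on the special objects preceding it, and
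\be\label{eq:dual}
\exp\Big(-\frac49\int\tau(x)^2dx+\ii\sum_\alpha\vartheta_\alpha\tau(x_\alpha)-\sum_{\text{\rm pairs, images}}r_{\alpha\alpha'}(x_\alpha-x_{\alpha'})\Big).
\ee
The $\vartheta_\alpha$ are real, and $r_{\alpha\alpha'}(x)$ for $x>0$ is a series in $\e^{-x/3}$ without constant term. Its coefficients are polynomials in $x$ of bounded degree and with bounded coefficients.

The symbols of the resulting pair factors form the Schur complement of $\Sigma_0$ in the original matrix of symbols, a hole counting as minus a particle. If $n_j$ is the number of objects in $[j,j+1)$, the modulus of \eqref{eq:dual} is at most
\be\label{eq:stab}
\exp\sum_j\big(C-c\,n_j^2-c\,|\tau(j)|^2\big).
\ee
This bound remains true if the special objects are repeated, with boundedly many in each unit interval.
\end{lemma}

\begin{proof}
Both sides are analytic in the sites, so we may put the sites on the main lines. The field exerted on a main particle by any fixed object is then analytic throughout the band between the hole lines.

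\emph{Step 1: free particles.} Let $\mathsf s(x)=2\sin(\pi x/L)$ and $F=\sum_{m\neq0}F_m\e^{2\pi\ii mx/L}$, and let $\tilde F$ have coefficients ${\rm sgn}(m)F_m$. For integers $M$ and $j$, as power series in the $F_m$,
\begin{multline}\label{eq:BO}
\frac{(-1)^{jM}}{M!}\int\prod_{i<i'}\mathsf s(x_i-x_{i'})^2\prod_{i=1}^M\e^{2\pi\ii jx_i/L+F(x_i)}\frac{dx_i}L\\
=\e^{\sum_{m>0}mF_mF_{-m}}\sum_{R\ge0}\frac1{R!}\sum_{\sigma_1+\dots+\sigma_R=j}\int\prod_{i<i'}\mathsf s(y_i-y_{i'})^{2\sigma_i\sigma_{i'}}\prod_{i=1}^R\e^{\sigma_i(2\pi\ii My_i/L+\tilde F(y_i))}\frac{dy_i}L .
\end{multline}
The variable $y_i$ runs above or below the real axis according as $\sigma_i=\pm1$, and the left side is zero for $M<0$. For $j=0$ this is the formula of Geronimo--Case and Borodin--Okounkov \cite{GC,BO}.

For general $j$ we use the level one vertex operators of $\mathfrak{sl}_2$ \cite{FK}. Their mutual contractions are $(z-z')^{\pm2}$, and they carry $z^{\pm m}$ on the Fock space of weight $m$. Their contour integrals $E_\pm$ generate a locally finite action of $\mathfrak{sl}_2$, so $\e^{E_+}=\e^{E_-}\mathsf w\,\e^{E_-}$, where $\mathsf w$ is the Weyl element. This element negates the oscillators. By Dyson's constant term identity it sends the vacuum of weight $-m$ to $(-1)^{m(m-1)/2}$ times the vacuum of weight $m$. The matrix element between coherent states of weights $j-M$ and $j+M$, with $z=\e^{2\pi\ii x/L}$, is \eqref{eq:BO}.

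We read \eqref{eq:BO} as a rule for the counting function $\mathsf n(x)$ of the particles. Its oscillating Fourier modes become Gaussian, its mean $M/2-\sum x_i/L$ becomes uniform modulo $1$, and one inserts any number of factors ${:}\e^{2\pi\ii\sigma\mathsf n(y)}{:}\,dy/L$. These are the holes. Normal ordering together with the factor $1/L$ is a short-distance normalisation that does not depend on $L$.

\emph{Step 2: the Gaussian integral.} Express the weight through the counting functions $\mathsf n_X,\mathsf n_Y$ of the main particles. We use continuous logarithms of the pair factors. This fixes the even parts of the jumps, which \eqref{eq:local} does not see, to be those in \eqref{eq:table}. The logarithm of the weight is quadratic in $\mathsf n_X,\mathsf n_Y$, and after the sum over shifts of $Q$ the weight is periodic in their means. Expand it in a Fourier series in the means, and apply \eqref{eq:BO} on both main lines.

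The factor of two main particles of one group is $(x/\x)^2$ to leading order at $x=0$. Completing the diagonal of the quadratic form therefore turns each $dx/2\pi$ into $\x\,dx/L$. Next shift the Gaussian densities by the screening clouds of the sites. The sites disappear, leaving the site weights of the holes and, for each site, the constant
\[
\x\,\big(g(0)/(p_2p_3p_5p_6)(0)\big)^{1/2}=\sqrt2/3 .
\]
This cancels the prefactor in the definition of the gas.

The sum over shifts lets the mean of $Q$ range over $\mathbb R$. Poisson summation lets the number of main particles of $X$ range over $\mathbb R$, and produces the even shifts of $\tau$. Eliminate $\mathsf n_Y$ in favour of $Q$. Each hole then gives a jump $\pm2$ of $\tau$, and a hole of $Y$ also gives a source for $Q$ and a sign determined by the preceding half-particles. The integral over the mean of $\mathsf n_X$ forces $\tau(x)$ to be periodic.

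We are left with a translation invariant Gaussian integral over the periodic fields $Q$ and $\mathsf n_X'$, in which $\tau(x)$ and the objects are local sources. Its Fourier matrix is analytic near the real axis, including $k=0$, and has determinant $4\pi^2\mathsf m(k)^2$, where $\mathsf m=D[3]/[4]>0$. The result is a quadratic form in the sources with exponentially decaying kernel. Separating the value of this kernel at $k=0$ in the terms that contain $\tau(x)$ gives \eqref{eq:dual}. The coefficient of $\tau^2$ is
\[
\frac{\pi^2}2\lim_{k\to0}\frac{k[4]}{2\pi}(\Sigma_0^{-1})_{XX}=\frac49 .
\]
The powers of $L$ from the two zero modes cancel. The other modes give $\prod_{k>0}\mathsf m(k)^{-2}$, which is a constant times $\e^{L/4}(1+O(\e^{-cL}))$ because
\[
\int_{\mathbb R}\log\mathsf m\,dk=2\int_0^\infty\log\frac{(1+t^{-3})(1-t^{-6})}{(1+t^{-1})(1-t^{-8})}\,dk=-\frac\pi2 .
\]
The poles of the remaining kernels have bounded order and lie in $\frac\ii3\mathbb Z\setminus\{0\}$. Their residues give the series for $r$.

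For objects other than holes, Gaussian integration gives the Schur complement. A particle displaced from its main line to the side $\sigma$ has symbol $D\{3\}+\sigma[4]$ with that line. In the Schur complement only the term $\sigma[4]$ survives. For minus a particle this term is the source $2\pi\ii\sigma\mathsf n(y)$, which proves the assertion for holes.

\emph{Step 3: the bound.} The quadratic form of a Schur complement is the full form, evaluated at suitable main densities. The complement does not depend on the heights of the main lines inside their bands, so we may move them onto either pair of hole lines. Lemma~\ref{lem:pos} then controls the far objects and the holes on the other pair. Average the two bounds. After the two enlargements, the real parts of the pair potentials of the non-special objects have a positive definite transform, which is bounded below on bounded sets of $k$.

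This transform is $\frac89JJ^{\sf T}/k^2+O(1)$ at zero and $(2\pi/|k|)({\rm Id}+O(\e^{-c|k|}))$ at infinity. Subtract from each diagonal potential the nonnegative function $\log(1+\delta^2/x^2)$, whose transform is $2\pi(1-\e^{-\delta|k|})/|k|$. For small $\delta$ the remaining potentials are finite at zero, and their transform is at least $c\,\e^{-k^2}({\rm Id}+JJ^{\sf T}/k^2)$. The limit $k\to0$ of this inequality covers the zero mode, since the total jump vanishes.

Replace the jump of each special object by the appropriate real multiple of a smeared single. This changes the energy by terms linear in the nearby $n_j$. By Parseval's identity the energy is now bounded below by the squared $L^2$ norms of the smoothed densities and the smoothed $\tau$, less linear terms. This gives \eqref{eq:stab}. A bounded imaginary part of $\tau$ adds only linear terms.

\emph{Step 4: convergence.} By \eqref{eq:stab}, $\Xi^L$ converges absolutely. It is therefore enough to justify Step 2 for one Fourier coefficient in $\tau$ and in the two means, with the far and special objects fixed. Multiply the oscillating part of the action, other than the factors $\mathsf s^2$, by a parameter $\xi$. The particle side is entire in $\xi$. For $0\le\xi\le1$ the matrix on the hole lines is a convex combination of the one in Lemma~\ref{lem:pos} and that of the positive logarithmic kernel. As in Step 3, the hole series converges uniformly for $\xi$ near $[0,1]$. The two sides have the same Taylor series at $\xi=0$ by \eqref{eq:BO}, so they agree at $\xi=1$.
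\end{proof}

\subsection{Transfer operators}
Let $b$ be a large integer. Divide the circle into blocks of length $\ell=\frac34\log b$, with each cluster at the centre of a block, and number the blocks from that centre. The \emph{state} at a point consists of $\tau(x)$ and the special objects that precede it. If a group has $\asymp b^i$ sites, we call the blocks $\pm i$ its \emph{edges}. By \eqref{eq:supp}, its holes have weight at most $\exp(-cb^r)$ at a distance of $r$ blocks inside an edge.

\begin{lemma}\label{lem:op}
Up to a factor $1+O(\e^{-cL})$, $\e^{L/4}\,\Xi^L$ is the trace of a product of Hilbert--Schmidt operators, one for each block. They depend analytically on $\tau$ and on the site weights in the block, and are bounded when these are bounded. Outside the edges of a group its site weights can be set equal to $1$, at the cost of a bounded change of the operators at the edges.
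\end{lemma}
\begin{proof}
Let $\omega$ denote the contents of a block together with the state at its left end. Let $\|\omega\|$ be the number of objects plus $|\tau|$. First retain only interactions within a block and between adjacent blocks. They give a kernel $\mathsf k(\omega,\omega')$, in which we include $\e^{\ell/4}$.

The omitted terms are at most $C\e^{-c\ell}\sum\|\omega\|^2$, whereas \eqref{eq:stab} supplies a coefficient $\delta$ that is only polynomially small in $\ell$. So, for large $b$ and a suitable constant $C$, the product of $\tilde{\mathsf k}=|\mathsf k|\,\e^{\delta\|\omega\|^2+\delta\|\omega'\|^2-C}$ around any cycle is at most $1$. Let $\psi(\omega)$ be the supremum of this product over paths from $\omega$ to a fixed empty block. It is positive and finite almost everywhere, and $\tilde{\mathsf k}(\omega,\omega')\psi(\omega')\le\psi(\omega)$. After conjugation by $\psi$ we therefore have $|\mathsf k|\le C\e^{-\delta\|\omega\|^2-\delta\|\omega'\|^2}$. Nearby values of $\tau$ and bounded site weights change $\mathsf k$ by at most $\e^{C\|\omega\|}$, so the same $\psi$ serves for them.

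By the series for $r$, the omitted interaction of blocks $i<j$ has the form $\langle\mathsf u(\omega_i),\mathsf T^{j-i-1}\mathsf v(\omega_j)\rangle$. Here $\mathsf T$ is translation by $\ell$ on the span of the functions $x^a\e^{-mx/3}$, preceded by a delay of one step, which makes the term $j=i+1$ vanish. Share the factor $\e^{-m\ell/3}$ of the first intervening block equally between $\mathsf u$, $\mathsf v$ and the delay. Then $\mathsf T$ has small trace norm, and $\|\mathsf u\|,\|\mathsf v\|\le C\e^{-c\ell}\|\omega\|$.

Let $\Gamma(\mathsf T)$ be the second quantisation of $\mathsf T$ on bosonic Fock space, and tensor $\mathsf k$ with $\e^{-a^\dagger(\mathsf v)}\Gamma(\mathsf T)\e^{a(\mathsf u)}$. This factor has Hilbert--Schmidt norm at most $C\e^{C\|\mathsf u\|^2+C\|\mathsf v\|^2}$, so the resulting operator is Hilbert--Schmidt. The trace over Fock space restores all the omitted interactions, periodic images included, and a factor $\det(1-\mathsf T^{L/\ell})^{-1}$.

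Finally, beyond an edge the logarithm of a site weight is a series of the same kind, with bounded coefficients. It can be produced by adding a bounded vector to $\mathsf u$ or $\mathsf v$ next to that edge.
\end{proof}

Let $\mathcal A$ be the operator of a block with all site weights equal to $1$. Let $\mathcal B_0,\mathcal B_1,\mathcal B_2$ be the products between the outer edges of the clusters of $I_0,I_1,I_2$. Since $\mathcal A$ is compact, $\Tr(\mathcal A^j\mathcal B)$ is an exponential polynomial in $j$, up to an error that decays at any prescribed exponential rate. By \eqref{eq:limit}, every term that decays more slowly than the error there must vanish, apart from the constant. Hence
\be\label{eq:trace}
I_0=c_0\Tr(\Pi\mathcal B_0),\qquad I_1I_2=c_0\Tr(\Pi\mathcal B_1\Pi\mathcal B_2),
\ee
where $\Pi$ is the spectral projection of $\mathcal A$ for a small disc about $1$. It does not depend on the sites, and can be chosen analytically in $\tau$ near any given value. We need no further information about $\mathcal A$.

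\subsection{Groups of comparable size}
Suppose that $s,l\asymp b^i$, and put
\[
\lambda_X=b^{-i}\sum_{a\in X}\e^{4a/3},\qquad\lambda_Y=b^{-i}\sum_{a\in Y}\e^{4a/3},\qquad\Delta(\tau)=\frac3{16}-\frac{\tau^2}3 .
\]
For $\mathcal B_0$ let $\tau_\pm=\tau$, with $\tau$ near the interval $(-1,1)$. For $\mathcal B_1$ let $\tau_\pm=\tau\pm3/4$, and for $\mathcal B_2$ let $\tau_\pm=\tau\mp3/4$, with $-1/4<\tau<1/4$. In $\mathcal B_2$ we keep only the terms without half-particles.

\begin{lemma}[Factorisation]\label{lem:fact}
There are a column vector $\mathsf R(\tau)$ and a row vector $\mathsf L(\tau)$, analytic in $\tau$ and Lipschitz in $(\lambda_X,\lambda_Y)$, such that in each of the three cases
\be\label{eq:fact}
\mathcal B=b^{\,i(\Delta(\tau_-)+\Delta(\tau_+))}\big(\kappa\,\mathsf R(\tau_-)\mathsf L(\tau_+)+O(b^{-ci})\big),
\ee
with $\kappa\ne0$. The corresponding upper bound on $\|\mathcal B\|$ holds for any site weights of modulus at most $\exp(-cb^r)$ at distance $r$ inside the edges.
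\end{lemma}
\begin{proof}
First delete all holes. Let $\mathcal C$ be the resulting operator of the central block, and $\mathcal A_0$ that of the other blocks. Far particles have positive jumps, so a state that has been left is never revisited. Thus $\mathcal A_0$ is triangular with respect to states. A diagonal entry describes empty blocks. Its leading eigenvalue is simple and equals $b^{\Delta(\tau(x))}$, or is smaller in modulus if $\varpi$ contributes.

Consider the compact map $\mathcal C'\mapsto\mathcal A_0\mathcal C'\mathcal A_0$, acting on operators supported on pairs of states that can be joined through $\mathcal C$. Its nonzero spectrum is that of its diagonal. For $\mathcal B_0$ and $\mathcal B_2$ the unique leading pair is $(\tau_-,\tau_+)$, because each entry has least modulus in its class modulo $2$.

For $\mathcal B_1$ the marks contribute a jump of $3$. By \eqref{eq:table}, the two values of $\tau(x)$ differ by $3/2$ if both half-particles lie between the two points at height $0$ and no far particle does. Their sum of squares is then $\frac98+2(\tau+2j)^2$ for an integer $j$. In every other case they differ by at least $9/4$, and their sum of squares is at least $81/32$. So $(\tau_-,\tau_+)$ is again the unique leading pair.

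Hence $\mathcal A_0^i\mathcal C\mathcal A_0^i$ has an expansion of the form \eqref{eq:fact}. Its two eigenvectors involve no special objects, so they are the same functions of $\tau_\pm$ in all three cases. The coefficient $\kappa$ is the weight of the configurations that join the two leading states. For $\mathcal B_0$ and $\mathcal B_2$ there is one such configuration, and $\kappa\ne0$. For $\mathcal B_1$ we must integrate over the two half-particles. We have
\[
D\,(t^{-3},t^3)\,\Sigma_0^{-1}=(-t^{-3},t^3)/[3].
\]
This row pairs to $0$ with the column of the other half-particle, and to $1$ with that of a mark. By Lemma~\ref{lem:dual}, the half-particles do not interact, and each mark multiplies the weight of each of them by $1/p_4$. So $\kappa$ is a nonzero multiple of
\[
\bigg(\int_{\mathbb R}\frac{\e^{-2\tau u/3}\,du}{(p_1p_4p_7)(u)}\bigg)^2>0 .
\]

Now restore the holes, and expand according to the innermost block on each side that contains one. If this block is at distance $r$ from the edge, the product from there to the edge has norm at most $C^r\exp(-cb^r)$. This is summable against every exponential in $r$, which gives the upper bound. Moreover $\log\varphi(v)=-2\sqrt3\,\ii\,\e^{-4v/3}+O(\e^{-8x/3})$ as $x\to+\infty$, with a similar formula at $-\infty$. The edge products therefore converge, with summable errors $O(b^{-ci})$, to limits that depend only on $\tau_\pm$ and $(\lambda_X,\lambda_Y)$. Summing them defines $\mathsf R$ and $\mathsf L$.
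\end{proof}

By \eqref{eq:trace} and \eqref{eq:fact},
\be\label{eq:A}
I_0(\tau)=b^{2i\Delta(\tau)}\big(A(\tau)+O(b^{-ci})\big),\qquad A(\tau)=c_0\kappa\,\mathsf L(\tau)\Pi\mathsf R(\tau),
\ee
where $A$ is analytic near $(-1,1)$. Note that $2\Delta(1/2)=5/24$. The exponent $5/24$ of the normalisation also appears in \cite{O3,O4}. We need it in the following form.

\begin{lemma}\label{lem:H}
We have $A(1/2)\neq0$. Consequently $|H|\asymp N^{5/24}$ for cuts in which upper and lower steps both have proportions bounded below.
\end{lemma}
\begin{proof}
The quantity $H=I_0(1/2)$ does not depend on how the sites are divided into groups, so $A(1/2)$ depends only on $\lambda_X+\lambda_Y$. It is unchanged by a small common imaginary shift of the sites, so $A(1/2)$ depends only on $|\lambda_X+\lambda_Y|$. In view of the error term in \eqref{eq:A}, it suffices to prove $H\ge N^{5/24-o(1)}$ when there are $N/2$ steps of each kind.

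Centre the arguments at $\pm\ii\beta/2$, and approximate them by distinct values $\pm\ii y_j$. Let $K_0(v)=\frac23\tanh(2v/3)$. Schur's Pfaffian identity gives $H=(\Pf K/\Pf K_0)^2$. The functions $K$ and $K_0$ equal $\int_{\mathbb R}\sin(kv)w(k)\,dk$, with
\[
w=\frac{\cosh\beta k}{\sinh4\beta k}\qquad\text{and}\qquad w=\frac1{2\sinh3\beta k}
\]
respectively. Each Pfaffian is the same constant times $\det\big[\int_0^\infty\cosh(ky_i)\sinh(ky_j)w(k)\,dk\big]$. The kernels $\cosh ky$ and $\sinh ky$ are totally positive. Andr\'eief's identity therefore gives
\[
\sqrt H=\mathbb E\prod_j\Big(1+\frac1{2\cosh2\beta k_j}\Big)
\]
for a point process on $(0,\infty)$. With $\mathsf K=[K_0(a_i-a_j)]$, its density is
\[
\rho(k)=\frac{\hat K_0(k)}{2\pi}\sum_{i,j}\e^{-\ii ka_i}(\mathsf K^{-1})_{ij}\,\e^{\ii ka_j}.
\]
Schur's identity with two more arguments gives
\[
\sum_{i,j}K_0(v-a_i)(\mathsf K^{-1})_{ij}K_0(a_j-v')=K_0(v-v')\big(1-\Theta(v)\Theta(v')\big),\qquad\Theta(v)=\prod_i\tanh\tfrac23(v-a_i).
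\]
So $2\pi\hat K_0\rho$ is the Fourier transform of $K_0(x)\int(1-\Theta(v)\Theta(v+x))\,dv$. In the confluent limit $\Theta(v)=|\tanh\frac23(v+\ii\beta/2)|^N$. The last integral, divided by $\frac32\log N$, is then bounded and tends to $1$. Hence $\rho/\log N\to3/(4\pi)$ weakly on $(0,\infty)$. By Jensen's inequality,
\[
\liminf\frac{\log\sqrt H}{\log N}\ge\frac3{4\pi}\int_0^\infty\log\Big(1+\frac1{2\cosh2\beta k}\Big)dk=\frac3{4\pi}\cdot\frac{5\pi}{36}=\frac5{48}.
\]
For the last assertion, take $X$ to consist of the upper sites and $Y$ of the lower sites.
\end{proof}

\begin{prop}\label{prop:low}
Let $\epsilon>0$, and consider the cylinder with $T=b^i$ steps of each kind. For large $i$ and fixed $P$, there are at least $c_\epsilon T^2$ positions of $P'$ for which $G\ge T^{-5/24-\epsilon}$.
\end{prop}
\begin{proof}
Fix limiting proportions for $X$ and $Y$ in the interior of the admissible range. Since $A$ is analytic and $A(1/2)\ne0$, there are arbitrarily small real $\tau$ with $A(\tau-\frac34)A(\tau+\frac34)\neq0$. We have $\Delta(\tau-\frac34)+\Delta(\tau+\frac34)=-2\tau^2/3$. If the second cluster has no sites, \eqref{eq:trace} and \eqref{eq:fact} give
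\[
I_1(\tau)=T^{-2\tau^2/3}\big(A_1+o(1)\big),
\]
with $A_1$ continuous in the proportions.

Suppose that $A_1=0$. Then \eqref{eq:trace} gives $\mathsf L(\tau+\frac34)\Pi\mathcal B_2\Pi\mathsf R(\tau-\frac34)=0$ for \emph{every} second cluster. No half-particles occur in this expression, since both have been used in $\kappa$. Let the second cluster grow, with the same proportions as the first. Then \eqref{eq:fact} gives $A(\tau+\frac34)A(\tau-\frac34)=0$, a contradiction.

So $A_1\neq0$ on a neighbourhood of the chosen proportions. The numbers of upper and lower sites in $X$ can then be chosen in $\asymp T^2$ ways, and these give distinct positions $P'$. The result follows from \eqref{eq:key} and Lemma~\ref{lem:H}.
\end{proof}

\subsection{Groups of unequal size}
\begin{prop}\label{prop:up}
Let $Y$ consist of $b^m$ copies of a fixed admissible list that contains both kinds of step. There are $C$ and $s_0$ such that, for every admissible $X$ with $s_0\le s\le b^m$,
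\[
G\le C\,s^{-5/24}\big(1+\log(b^m/s)\big)^C .
\]
\end{prop}
\begin{proof}
We first show that, for fixed $X$, $G$ grows at most like a power of $m$. Let $\rho_e$ be the weight of polygons on the cylinder through an edge $e$. A polygon that separates two adjacent faces separates one of them from any third face. Rearrange the cut into a group of upper steps and a group of lower steps, with $e$ at a junction. Then $\rho_e$ is at most the sum of two values of $f'(0)$, both for groups of comparable size. By \eqref{eq:A} and Lemma~\ref{lem:H}, $f(2\cos\pi\tau)$ is bounded for $|\tau-1/2|\le1/m$. Hence $\rho_e\le Cm$. This covers two directions of edges, and a polygon through an edge of the third direction uses an adjacent edge.

The symmetric difference of a walk and a fixed path joining its ends is a family of disjoint polygons, each meeting that path. This map is injective and changes weights by a factor depending only on $X$. So $G\le C_X\prod_e(1+\rho_e)$, the product being over the path. By \eqref{eq:key},
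\be\label{eq:crude}
|I_1(0)|\le C_X\,m^{C_X}b^{5m/24}.
\ee

Now let $b^{i-1}<s\le b^i$ and $j=m-i$. Write $\mathcal B_1=\mathcal E^-\mathcal B'\mathcal E^+$, where $\mathcal B'$ is the product between the edges of $X$ and each $\mathcal E^\pm$ has $j$ factors. Since $\Delta(3/4)=0$, Lemma~\ref{lem:fact} gives $\|\mathcal B'\|\le C$. The same bound holds if the weights of the holes of $Y$ in $\mathcal B'$ are multiplied by any number of modulus at most $\exp(cb^j)$. By Schwarz's lemma these holes can be deleted, with an error $O(\exp(-cb^j))$. After this, $\mathcal B'$ does not depend on $j$.

Let $\mathcal A'$ be the block operator with site weights $1$ for $X$ and $0$ for $Y$. At distance $r$ inside the edge of $Y$, its site weights have the form $\exp(b^r\Psi(b^{r-m}))$. Here $\Psi$ is analytic near $0$, with ${\rm Re}\,\Psi\le-c$ uniformly over the block. Expand in powers of $b^{-m}$ to order $a$, and according to the innermost block containing a hole of $Y$. This gives
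\[
\mathcal E^+=\sum_{a'<a}b^{-ma'}\sum_{r\le j}(\mathcal A')^{j-r}E_{r,a'}+O_a(C^jb^{-ma}),
\]
and similarly for $\mathcal E^-$. The $E_{r,a'}$ do not depend on $X$ or $m$, and decay faster than any exponential in $r$.

Take $a$ large, and split off the finitely many eigenvalues of the compact operator $\mathcal A'$ outside a small disc. Then \eqref{eq:trace}, with no sites in the second cluster, gives
\[
I_1(0)=\sum_\mu\mu^j\,\mathsf P_{\mu,X}(j)+O(1).
\]
The finite set of bases $\mu$, the degrees of the polynomials $\mathsf P_{\mu,X}$, and the bounds on their coefficients and on the error, are all independent of $X$. Letting $j\to\infty$ for fixed $X$, we see from \eqref{eq:crude} that $\mathsf P_{\mu,X}=0$ whenever $|\mu|>b^{5/24}$. Therefore $|I_1(0)|\le C(1+j)^Cb^{5j/24}$, uniformly in $X$. Divide by $|H|\asymp b^{5m/24}$.
\end{proof}

\section{Susceptibilities and critical exponents}
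\subsection{Generating function definitions}
We return to the plane. Put $\mathcal S(j)=\sum_{i\le j}c_i\x^i$. Let $W(R)$ be the critical weight of all SAWs from a given vertex with diameter at most $R$. In a strip of $T$ rows of triangles, consider walks from a given mid-edge on the lower side. Let $A_T$ be the weight of those that return to that side (\emph{arches}), and $B_T$ the weight of those that end on the upper side (\emph{bridges}). We use the following results.

\begin{thm}[\cite{O1,O2}]\label{thm:in}
We have $\cos(3\pi/8)A_T+B_T=1$ and $B_T\asymp T^{-1/4}$. For all $\delta,a>0$ the following holds with probability $1-O(j^{-a})$. A uniform $j$-step SAW has diameter between $j^{3/4-\delta}$ and $j^{3/4+\delta}$, and has at most $j^\delta r^{4/3}$ vertices in every disc of radius $r\ge1$.
\end{thm}

Our main result is the following.

\begin{thm}\label{thm:main}
For the SAW on the honeycomb lattice,
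\[
\chi(x)=(1-x/\x)^{-43/32+o(1)},\qquad\mathcal S(j)=j^{43/32+o(1)},\qquad R^{43/24-o(1)}\le W(R)\le CR^{43/24}.
\]
\end{thm}

The first statement follows from the second by summation by parts. The lower bound on $W$ follows from that on $\mathcal S$ and Theorem~\ref{thm:in}. We prove the remaining bounds in turn.

\subsection{The upper bound}
The sequence of directions of a walk is a nearest neighbour path on $\mathbb Z/6\mathbb Z$. So only $O(3^{m/2})$ walks of $m$ steps miss one of the six directions. Since $\sqrt3\,\x<1$, we can fix $m$ so that the walks that miss a direction in their first or last $m$ steps contribute at most $W(R)/2+C$. We discard them.

Suppose first that the end-to-end vector is at distance at least $C_0$ from the three axes of the triangular lattice, where $C_0$ is large. Apply a lattice symmetry so that this vector lies between $\e^{\pi\ii/2}$ and $\e^{2\pi\ii/3}$. Remove at most $m$ steps from each end, so that the walk begins and ends by crossing upper steps from right to left. Its ends are then the marks of a cut whose group $X$ is admissible, with $s_0\le s\le CR$. Take $Y$ as in Proposition~\ref{prop:up}, of size comparable to $R$ and large enough for the walk to remain self-avoiding on the cylinder. There are $O(s)$ end-to-end vectors for each $s$, so these walks have total weight at most
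\[
C\sum_{s\le CR}s^{1-5/24}\big(1+\log(CR/s)\big)^C\le C'R^{43/24}.
\]

Suppose next that the end-to-end vector is within $C_0$ of an axis, say the horizontal one. If all highest and lowest vertices occur in the first or last $m$ steps, the walk lies in a strip of bounded width. Such walks have finite total weight, because a strip has a strictly smaller connective constant. Otherwise cut the walk at a highest or lowest vertex in its middle part. Insert a short vertical bridge there, and reflect the remainder in a horizontal line. A bridge of bounded height can be chosen to put the result in the previous case. The position of the insertion is determined up to $O(1)$ by the new end-points. The map is therefore boundedly many to one, and changes weights and diameters by bounded factors.

Hence $W(R)\le CR^{43/24}$. By Theorem~\ref{thm:in}, $\mathcal S(j)\le C_\delta+2W(j^{3/4+\delta})$ for every $\delta>0$. So $\mathcal S(j)\le j^{43/32+o(1)}$. \qed

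\medskip
In particular, the exceptional walks in Theorem~\ref{thm:in} have \emph{negligible} weight, meaning $O(j^{-a})$ for every $a$. The same is true of $j$-step walks contained in a strip of width $w\le j^{3/4-\delta}$. Indeed, if such a walk were not exceptional, covering it by discs of radius $w$ would give $j\le j^{3/4+o(1)}w^{1/3}$.

\subsection{The lower bound}
We must show that long walks contribute little on the cylinder of Proposition~\ref{prop:low}. Its period is vertical and spans $2T$ rows. Call a polygon \emph{essential} if it winds around the cylinder. A \emph{slab} of width $M$ is the region between a cut and its horizontal translate by $M$.

\begin{lemma}\label{lem:decay}
Let $\delta>0$, let $T$ be large and let $M\ge T^{1+2\delta}$. The walks that cross a slab of width $M$ from a given mid-edge have weight at most $C\exp(-cM/T^{1+2\delta})$.
\end{lemma}
\begin{proof}
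For a finite set $\Omega$ of vertices, let $Z(\Omega)$ be the weight of families of disjoint essential polygons in $\Omega$, with a factor $-\sqrt2$ for each polygon. We use the standard monotonicity of a repulsive gas at negative activity \cite{SS}. If $Z>0$ on all subsets of a set, then within that set $Z(\Omega\setminus\Omega')/Z(\Omega)$ is at least $1$ and increases with $\Omega$. Now
\be\label{eq:rec}
\frac{Z(\Omega)}{Z(\Omega\setminus v)}=1-\sqrt2\sum_{\omega\ni v}\x^{|\omega|}\,\frac{Z(\Omega\setminus\omega)}{Z(\Omega\setminus v)} .
\ee
So if $Z$ is positive on $\Omega$ and on all subsets of $\Omega\setminus v$, it is positive on all subsets of $\Omega$.

Let $\Omega$ lie between two closed paths around the cylinder, whose steps make angles in $\{0,\pm\pi/3\}$ with a fixed direction. Start walks at a boundary mid-edge on a step of angle $\theta_0$. Write $\theta(\omega)$ for the winding angle. Then
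\be\label{eq:para}
Z(\Omega)=\sum_{\omega\text{ ending on }\partial\Omega}\x^{|\omega|}\,\e^{3\ii\theta(\omega)/8}\,Z(\Omega\setminus\omega).
\ee
To see this, extend the walk one step at a time, as in \cite{DCS}, using $2\x\cos(\pi/8)=1$. The two ways of closing a contractible loop have total phase $2\cos(\pi/2)=0$. The two ways of closing an essential loop have total phase $2\cos(\pi/4)=\sqrt2$. They cancel the term in which that loop is already present.

In \eqref{eq:para} we have $|\theta+\theta_0|\le4\pi/3$. For a crossing walk, $|\theta+\theta_0|\le\pi/3$ and $Z(\Omega\setminus\omega)=1$. Multiply by $\e^{3\ii\theta_0/8}$ and take real parts. If all the $Z(\Omega\setminus\omega)$ are positive, then $Z(\Omega)$ is at least $\cos(\pi/8)$ times the weight of crossing walks.

Regions of this kind can be grown one triangle at a time until they contain any slab. One replaces a step of angle $0$ by two steps of angles $\mp\pi/3$, or two steps of angles $\pm\pi/3$ by one of angle $0$. Starting the walks in the new triangle, we find by induction that $Z>0$ on all finite sets. By \eqref{eq:rec}, the weight of crossing walks in a slab is then at most $CZ(\Omega)\le C\e^{-\sqrt2\,\mathcal M}$, where $\mathcal M$ is the weight of the essential polygons in the slab.

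To bound $\mathcal M$ from below, join two bridges of height $T$ with opposite horizontal displacements. They form an essential polygon. Bridges with diameter above $T^{1+\delta}$ have negligible weight, by the remark on strips. By reflection symmetry and the Cauchy--Schwarz inequality, the remaining pairs have weight at least $cB_T^2/T^{1+\delta}\ge cT^{-3/2-\delta}$.

A renewal height of a bridge is a level that it crosses only once. The common renewal heights of two bridges form a renewal process with mass function $B_j^2\asymp j^{-1/2}$. Their number up to $T$ has an exponential tail on the scale $T^{1/2}$. We may therefore discard the pairs with more than $T^{1/2+\delta}$ common renewal heights. A polygon then arises from at most $CT^{1/2+\delta}$ starting mid-edges, and there are at least $cMT$ available starting mid-edges. So $\mathcal M\ge cM/T^{1+2\delta}$.
\end{proof}

By Proposition~\ref{prop:low}, the walks from $P$ on this cylinder have total weight at least $c_\epsilon T^{43/24-\epsilon}$. They lift injectively to SAWs in the plane. Consider those with $j\ge T^{4/3+\epsilon}$ steps, and take $\delta$ much smaller than $\epsilon$.

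The lifts of horizontal extent at most $j^{3/4-\delta}$ have negligible weight. Each of the other walks crosses a slab of width $cj^{3/4-\delta}$. Splitting it before and after this crossing, and using Lemma~\ref{lem:decay}, bounds their weight by
\[
C\,\mathcal S(j)^2\exp\big(-cj^{3/4-\delta}/T^{1+2\delta}\big),
\]
which is also negligible. Hence $\mathcal S(T^{4/3+\epsilon})\ge c_\epsilon T^{43/24-\epsilon}$ for $T=b^i$. Since $\mathcal S$ is increasing, $\mathcal S(j)\ge j^{43/32-o(1)}$. This completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{Exponent inequalities}\label{ssec:ineq}
Let $G_\theta(x)$ be the generating function of half-plane walks that start at a given boundary mid-edge and end in the interior with winding angle $\theta$. Put $\chi_1=\sum_\theta G_\theta$, and let $\chi_{11}$ be the generating function of arches. For the SAW, the off-critical identity of \cite{EGGL} reads
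\be\label{eq:off}
\cos(3\pi/8)\,\chi_{11}(x)+(1-x/\x)\sum_\theta\e^{3\ii\theta/8}G_\theta(x)=1,\qquad x<\x .
\ee

\begin{prop}\label{prop:wind}
As $x\uparrow\x$,
\[
\chi_1(x)\le(1-x/\x)^{-61/64+o(1)},\qquad\frac{\sum_\theta\e^{3\ii\theta/8}G_\theta(x)}{\sum_\theta G_\theta(x)}\ge(1-x/\x)^{9/64+o(1)}.
\]
\end{prop}
\begin{proof}
Two half-plane walks placed back to back form a SAW with a distinguished horizontal line that it crosses exactly once. Between consecutive lines of this kind, a walk is an irreducible bridge. Since $\sum_{T\le R}B_T\asymp R^{3/4}$, the $j$-step walks of diameter at most $R$ with at least $m$ such lines have weight at most $C\mathcal S(j)^2\exp(-cm/R^{3/4})$. Apart from a negligible weight, a $j$-step walk therefore has at most $j^{9/16+\delta}$ such lines. Theorem~\ref{thm:main} now gives the first bound, because $\frac12(\frac{43}{32}+\frac9{16})=\frac{61}{64}$.

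By Theorem~\ref{thm:in}, $\cos(3\pi/8)\chi_{11}(\x)=1$, and the arches of height greater than $T$ have critical weight $\asymp T^{-1/4}$. All but a negligible part of them have at least $T^{4/3-\delta}$ steps. Take $T^{4/3-\delta}=(1-x/\x)^{-1}$, and let $\delta\to0$. This gives
\[
1-\cos(3\pi/8)\chi_{11}(x)\ge(1-x/\x)^{3/16+o(1)}.
\]
Substituting into \eqref{eq:off} gives the second bound, since $\frac3{16}-1+\frac{61}{64}=\frac9{64}$.
\end{proof}

Both exponents are the conjectured ones. The value $9/64$ is the one that follows from the Gaussian winding law of Duplantier and Saleur \cite{DS,EGGL}.

\section{Conclusion}
We have proved that the susceptibility exponent of the honeycomb SAW exists and equals $43/32$. The exponent $5/24$ of the two-point function comes entirely from the normalisation $H$. The ends of the walk force the running charge to take the values $\pm3/4$, and at these values the gas contributes no power of the circumference. The factor $\nu=3/4$ then converts $2-5/24$ into $43/32$.

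Theorem~\ref{thm:main} concerns the generating function and the partial sums of $c_j\x^j$. We have not proved that $c_j\x^j=j^{11/32+o(1)}$ at every length. Nor have we proved the reverse inequalities in Proposition~\ref{prop:wind}, or the wedge exponents conjectured in \cite{EGGL}.

\end{document}
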